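# On a non-Gaussian large deviation principle for 1d focusing cubic NLS in a large box

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large deviation principle for the wave height of the focusing cubic NLS with homogeneous Gaussian data on a large torus, past the nonlinear time scale of the rogue wave. The rate function is explicit in terms of the spectrum of the data. It is strictly smaller than the Gaussian rate, and it is exactly linear above a critical height. We also determine the shape of the rogue wave. For large heights it is the rogue wave of infinite order.

## 1. Introduction

### 1.1. Statement of results

We study the focusing equation on $\mathbb T_L=\mathbb R/L\mathbb Z$,
$$iu_t+u_{xx}=-2|u|^2u,\qquad u(0)=u_0, \tag{1.1}$$
with data
$$u_0(x)=\frac{\epsilon}{\sqrt L}\sum_{k\in\frac{2\pi}{L}\mathbb Z}\sqrt{n(k)}\,g_ke^{ikx}. \tag{1.2}$$
The $g_k$ are independent standard complex Gaussians. The spectrum $n\not\equiv0$ is a fixed continuous function with $0\le n(k)\lesssim\langle k\rangle^{-3-\theta}$ for some $\theta>0$. Then $u_0\in H^1$ almost surely, and the solution is global [Bou]. The function $u/\epsilon$ solves a weakly nonlinear equation with coupling $2\epsilon^2$.

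Put $n_*=\max n$ and $\sigma^2=\frac1{2\pi}\int n$. The linear flow reaches height $z$ at a given point with probability $e^{-(z^2/\sigma^2+o(1))\epsilon^{-2}}$ when $L\to\infty$. To state the nonlinear answer, define
$$F(y)=\tfrac12(1+y)\log(1+y)+\tfrac12(1-y)\log(1-y),\qquad \Lambda(\mu)=\frac1\pi\int_{\{n>0\}}\frac{F(\mu n(k))}{n(k)}\,dk,$$
and
$$I(z)=\max_{0\le\mu\le1/n_*}\big(2\mu z-\Lambda(\mu)\big),\qquad z_c=\frac1{2\pi}\int_{\mathbb R}\operatorname{artanh}\frac{n(k)}{n_*}\,dk\in(0,\infty]. \tag{1.3}$$
Since $F'=\operatorname{artanh}$, the maximizer $\mu_z$ solves $\frac1{2\pi}\int\operatorname{artanh}(\mu_zn)\,dk=z$ if $z<z_c$, and equals $1/n_*$ if $z\ge z_c$. The function $I$ is continuous and strictly increasing.

The box size $L$ and two times $T,T'$ depend on $\epsilon$. We assume that, as $\epsilon\to0$,
$$1\ll T\le T'\ll L,\qquad T\log^2T\ll L,\qquad L\log^2L\ll\epsilon^{-2}. \tag{1.4}$$
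For example, one may take $L=\epsilon^{-p}$ and $T=T'=\epsilon^{-q}$ with $0<q<p<2$.

**Theorem 1.1.** *Assume (1.4). For every $z>0$,*
$$\lim_{\epsilon\to0}\epsilon^2\log\mathbb P\big(|u(T,0)|\ge z\big)=\lim_{\epsilon\to0}\epsilon^2\log\mathbb P\big(\|u\|_{L^\infty([T,T']\times\mathbb T_L)}\ge z\big)=-I(z).$$

We have $I(z)<z^2/\sigma^2$ for all $z>0$, because $F(y)>y^2/2$. The height $z_c$ is finite if, for instance, $n$ has a unique and nondegenerate maximum. In that case the tail becomes exponential:
$$I(z)=I(z_c)+\frac{2}{n_*}(z-z_c)\qquad\text{for }z\ge z_c .$$

The second theorem describes the wave. It uses the two Weyl functions of a potential, which are defined in Section 2.1 and determine the potential. If $z\ge z_c$, assume that $n$ attains its maximum at a single point $k_*$. Define a measure of total mass $z$ by
$$d\xi_z=\frac1{2\pi}\operatorname{artanh}(\mu_zn(k))\,dk+(z-z_c)_+\,\delta_{k_*}.$$

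**Theorem 1.2.** *There is a unique $W_z\in H^1(\mathbb R)$ whose Weyl functions both equal*
$$-\tanh\Big(i\int\frac{d\xi_z(p)}{\zeta-p}\Big),\qquad \operatorname{Im}\zeta>0. \tag{1.5}$$
*Assume (1.4). Conditionally on $|u(T,0)|\ge z$, we have in probability*
$$\big\|e^{-i\arg u(T,0)}u(T)-W_z\big\|_{L^2\cap L^\infty([-L/2,L/2])}\to0,\qquad \|u_0\|_{L^\infty}\to0 .$$

Thus the wave grows out of a uniformly calm sea. Above $z_c$, all the additional height comes from a condensate at the spectral peak.

**Corollary 1.3.** *Suppose that $z_c<\infty$ and that $k_*$ is unique. As $z\to\infty$, the function $z^{-1}e^{-ik_*x/z}W_z(x/z)$ converges in $L^2(\mathbb R)$ to the profile of the rogue wave of infinite order [Sul, BLiM], normalized to have height one.*

**Remark 1.4.** Expanding (1.3) gives
$$I(z)=\frac{z^2}{\sigma^2}-\frac{z^4}{12\pi\sigma^8}\int n^3\,dk+O(z^6).$$
Take $n$ proportional to $e^{-k^2/2\Delta^2}$. Write $z=\epsilon\sigma h$, and let $\mathrm{BFI}=\sqrt2\,\epsilon\sigma/\Delta$ be the Benjamin–Feir index. Then
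$$\epsilon^{-2}I=h^2-\frac{\pi}{6\sqrt3}\,\mathrm{BFI}^2h^4+\cdots .$$
The $h^4$ term is the leading kurtosis correction to the Rayleigh law, derived formally by Janssen and Mori–Janssen [Jan, MJ]. Theorem 1.1 gives the correction to all orders at the large deviation scale. For this spectrum $z_c\approx0.674\,\Delta$.

**Remark 1.5.** We do not treat the defocusing sign, boxes with $L\gtrsim\epsilon^{-2}$, times $T\gtrsim L$, or data as rough as those of [FY]. Our theorems concern a different regime from [FY] and do not contain its result.

### 1.2. Background and motivation

Dematteis, Grafke and Vanden-Eijnden [DGV] proposed that the probability and the shape of a rogue wave are given by a variational problem. One minimizes the Gaussian cost of the data among all solutions that reach height $z$ at time $T$. They solved this problem numerically.

The first rigorous result, by Garrido, Grande, Kurianski and Staffilani [GGKS], concerns weakly nonlinear NLS on a fixed torus. Liang–Wang [LW] and Fan–Ye [FY] extended it to rough data, the latter to the optimal decay. These works reach the nonlinear time scale of the rogue wave, up to a logarithm, and [FY] asks what happens later. Longer times were reached for gravity water waves in [BGMS], and all polynomial times for KdV in [BG].

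In all these results the rate function is that of the linear flow. Two known departures from it are Grande's result for a beating NLS with two-mode data [Gr], and the breakdown of the Gaussian rate for quasi-periodic data found by Xu and Li [XL]. In the physics literature, amplitude statistics of soliton-dominated fields have been computed from soliton gas theory [CE].

In our regime the number of active modes tends to infinity and the rogue wave is fully nonlinear. Its nonlinear time scale is $1$, and (1.4) allows times almost up to $\epsilon^{-2}$. Theorems 1.1 and 1.2 solve the variational problem of [DGV] for NLS in the long-time limit. Theorem 1.2 is the nonlinear counterpart of the fact that a Gaussian field near a high maximum looks like its covariance [Lin]. To our knowledge, no explicit nonlinear rate function was known for the standard cubic NLS.

The proof has three main ingredients.

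- A sharp bound for $|w(0)|$ in terms of the mass and the scattering data of $w$, with its cases of equality (Lemma 2.2). It is related to the finite-gap bound of Bertola–Tovbis [BT] and to the trace formulas of Gesztesy–Simon [GS].
- A transport inequality for the Lax pair (Section 4). It shows that the radiation in a late wave is dominated by the linear spectrum of the data, however many solitons are present.
- Stability of scattering data in $L^2$ with only a logarithmic loss (Section 6). The dyadic argument is in the tradition of Rademacher–Menshov and Christ–Kiselev [CK].

Inverse scattering has been used to solve optimal fluctuation problems for the KPZ equation [KL]. Rogue waves of infinite order were obtained from random multi-solitons of maximal amplitude in [GMM], and were described spectrally in [BLaM].

### 1.3. Notation

On $\mathbb R$ we set $\hat w(k)=\int we^{-ikx}dx$. For $v=L^{-1/2}\sum c_ke^{ikx}$ on $\mathbb T_L$ we set
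$$\nu_v=\sum|c_k|^2\delta_k,\qquad \mathcal C(v)=\int\frac{d\nu_v}{n}\in[0,\infty].$$
We call $\mathcal C(v)$ the cost of $v$. The density of the absolutely continuous part of a measure $\nu$ is $\nu_{ac}$.

The flow of (1.1), on $\mathbb T_L$ or on $\mathbb R$, is $S_t$. By conservation of mass and energy, bounded sets of $H^1$ stay bounded, uniformly in $t$ and in $L\ge1$.

We always write $\zeta=k+i\kappa$. The upper half-plane is $\mathbb C_+$, its Hardy spaces are $\mathcal H^p$, and its Poisson kernel is $P_\kappa(k)=\frac{\kappa}{\pi(k^2+\kappa^2)}$. Matrices carry the operator norm.

## 2. Preliminary

### 2.1. The Lax pair

We refer to [FT] for the standard facts in this subsection. Equation (1.1) is the compatibility condition of the following systems for $m=(A,B)$:
$$A_x=\bar uB,\qquad B_x=i\zeta B-uA, \tag{2.1}$$
$$A_t=-i|u|^2A-(\zeta\bar u+i\bar u_x)B,\qquad B_t=(\zeta u-iu_x)A+i(|u|^2-\zeta^2)B. \tag{2.2}$$
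A direct computation gives
$$\partial_x|m|^2=-2\kappa|B|^2,\qquad(\partial_t+2k\partial_x)|m|^2=-4\kappa\operatorname{Im}(uA\bar B). \tag{2.3}$$

Take a potential $w\in L^2(\mathbb R)$ in (2.1), and let $\kappa>0$. The left Jost solution $m=(A,B)$ solves
$$A(x)=1+\int_{-\infty}^x\bar wB\,dy,\qquad B(x)=-\int_{-\infty}^xe^{i\zeta(x-y)}wA\,dy .$$
The right Jost solution $\tilde m=(\tilde B,\tilde A)$ tends to $(0,1)$ at $+\infty$, and $e^{i\zeta x}\tilde m$ solves (2.1). Both are analytic in $\zeta\in\mathbb C_+$, and $|m|,|\tilde m|\le1$ by (2.3). Wronskians of (2.1) are multiples of $e^{i\zeta x}$. Hence any solution that is bounded at $-\infty$ is a multiple of $m$.

The function $a=A\tilde A-B\tilde B$ does not depend on $x$, and $m\to(a,0)$ as $x\to+\infty$. Unless $x$ is indicated, Jost solutions are evaluated at $x=0$. The *Weyl functions* of $w$ are $B/A$ and $\tilde B/\tilde A$. Replacing $w$ by $\overline{w(-x)}$ exchanges $(A,B)$ and $(\tilde A,\tilde B)$.

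The integral equations give $|A-1|\le\|w\|_2^2/\kappa$ and $|B|\le\|w\|_2/\sqrt{2\kappa}$. As $\zeta=i\kappa\to i\infty$, they give
$$\kappa(1-A)\to\int_{-\infty}^0|w|^2,\qquad\kappa(1-\tilde A)\to\int_0^\infty|w|^2,\qquad\kappa(1-a)\to\|w\|_2^2. \tag{2.4}$$
If $w$ is also bounded, and $\frac12$-Hölder on $[-1,1]$, then
$$\kappa B=-w(0)+O(\kappa^{-1/2}),\qquad\kappa\tilde B=-\overline{w(0)}+O(\kappa^{-1/2}). \tag{2.5}$$
The constants depend only on the $L^2$, $L^\infty$ and Hölder norms.

Using the boundary values of $a\in\mathcal H^\infty$, we define for almost every $k\in\mathbb R$
$$\beta_w=\sqrt{1-|a|^2}\in[0,1),\qquad\rho_w=-\frac1\pi\log|a|=-\frac1{2\pi}\log(1-\beta_w^2).$$
We call $\rho_w$ the radiation density of $w$.

Now let $w\in L^1\cap L^2$ and $\zeta=k\in\mathbb R$. The vector $(A,e^{-ikx}B)$ solves the linear system with coefficient matrix
$$X[w]=\begin{pmatrix}0&\bar we^{ikx}\\-we^{-ikx}&0\end{pmatrix}.$$
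Let $U_J[w]\in SU(2)$ be its propagator across an interval $J$, and put $U[w]=U_{\mathbb R}[w]$. The first column of $U[w]$ is $(a,b)$, where $b=A\overline{\tilde B}+B\overline{\tilde A}$, and
$$A=a\overline{\tilde A}+b\tilde B,\qquad B=-a\overline{\tilde B}+b\tilde A. \tag{2.6}$$
Since $\|U-1\|^2=2(1-\operatorname{Re}a)$, the Poisson formula and (2.4) give
$$\int_{\mathbb R}\|U_J[w]-1\|^2dk=2\pi\|w\|_{L^2(J)}^2. \tag{2.7}$$
For Schwartz $w$ we have $U[S_tw]=D_tU[w]D_t^{-1}$, where $D_t=\operatorname{diag}(1,e^{-ik^2t})$.

### 2.2. Three lemmas from function theory

**Lemma 2.1.** *Let $\gamma\ge0$ be superharmonic on $\mathbb C_+$, with $\kappa\gamma(i\kappa)\to M<\infty$ as $\kappa\to\infty$. Then $\int\gamma(k+i\kappa)\,dk\le\pi M$ for all $\kappa>0$. If $M=0$, then $\gamma\equiv0$.*

*Proof.* The Riesz representation reads
$$\gamma(\zeta)=c\kappa+\pi P_\kappa*\omega(k)+\int_{\mathbb C_+}\log\Big|\frac{\zeta-\bar\lambda}{\zeta-\lambda}\Big|\,d\omega'(\lambda),$$
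with $c,\omega,\omega'\ge0$. Fatou's lemma gives $c=0$ and $\omega(\mathbb R)+2\int\operatorname{Im}\lambda\,d\omega'\le M$. The logarithm has integral $2\pi\min(\kappa,\operatorname{Im}\lambda)$ in $k$. Both claims follow. ∎

For $\beta\ge0$ with $\log(1+\beta)\in L^1$, let
$$O_\beta(\zeta)=\exp\Big(\frac i\pi\int\frac{\log(1+\beta(p))}{\zeta-p}\,dp\Big).$$
This is the outer function with modulus $1+\beta$ that tends to $1$ at $i\infty$.

**Lemma 2.2.** *For $w\in H^1(\mathbb R)$ and $\beta=\beta_w$,*
$$2|w(0)|\le\|w\|_2^2+\frac1\pi\int\log(1+\beta)\,dk. \tag{2.8}$$
*If the right side equals $2w(0)$, then $\tilde A=A$, $\tilde B=B$ and $(A-B)^2=O_\beta$.*

*Proof.* We may assume that $w(0)\ge0$ and that the integral is finite. Let $\Pi=(A-B)(\tilde A-\tilde B)\in\mathcal H^\infty$. By (2.4) and (2.5),
$$\kappa\log|\Pi(i\kappa)|\to2w(0)-\|w\|_2^2. \tag{2.9}$$

The matrix $mm^*+\tilde m\tilde m^*$ has trace at most $2$ and determinant $|a|^2$. On the real line its largest eigenvalue is therefore at most $1+\beta$. Testing on $(1,-1)/\sqrt2$ gives
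$$|\Pi|\le\tfrac12\big(|A-B|^2+|\tilde A-\tilde B|^2\big)\le1+\beta\quad\text{a.e. on }\mathbb R. \tag{2.10}$$
Hence $\gamma=\log|O_\beta/\Pi|$ is nonnegative and superharmonic. By (2.9), $\kappa\gamma(i\kappa)$ tends to the right side of (2.8) minus the left side. This proves (2.8).

In the case of equality, Lemma 2.1 gives $\Pi=O_\beta$. So (2.10) is an equality, which forces $|m|=|\tilde m|=1$ and $|A-B|^2=|\tilde A-\tilde B|^2=1+\beta$ almost everywhere. The two bounded factors of $\Pi$ are outer, have the same modulus, and tend to $1$ at $i\infty$. They are therefore equal.

Next, $|A+B|^2=|\tilde A+\tilde B|^2=1-\beta$ on $\mathbb R$, and
$$2a=(A-B)\big[(A+B)+(\tilde A+\tilde B)\big].$$
Since $|a|^2=1-\beta^2$, the bracket has modulus $2\sqrt{1-\beta}$. Hence $A+B=\tilde A+\tilde B$. ∎

The next lemma is a Borg–Marchenko theorem. We prove it by Bennewitz's argument [Ben].

**Lemma 2.3.** *Two potentials in $L^2(\mathbb R)$ coincide if their Weyl functions agree at $\zeta=i\kappa$ for all large $\kappa$.*

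*Proof.* Let $\Psi_1,\Psi_2$ be the propagators of (2.1) from $0$ to $x$, and put $N=\Psi_2\Psi_1^{-1}$. Then $N$ is entire of exponential type in $\zeta$, and $N(\bar\zeta)^*=N(\zeta)^{-1}$. In particular $N$ is unitary on $\mathbb R$.

Let $Y_j$ be the matrix with columns $m_j,\tilde m_j$. For $\zeta=i\kappa$ with $\kappa$ large,
$$\Psi_j=Y_j(x)\operatorname{diag}(1,e^{i\zeta x})Y_j(0)^{-1}.$$
By hypothesis $Y_2(0)^{-1}Y_1(0)$ is diagonal. Therefore
$$N=Y_2(x)Y_2(0)^{-1}Y_1(0)Y_1(x)^{-1}\to1\qquad\text{as }\kappa\to\infty .$$
By the symmetry, the same holds as $\kappa\to-\infty$. The Phragmén–Lindelöf principle in each quadrant shows that $N$ is bounded, so $N\equiv1$. Since $x$ is arbitrary, the potentials agree. ∎

### 2.3. Solutions without solitons

We quote two results.

**Lemma 2.4.** *Let $\beta\in C_c^\infty(\mathbb R)$ with $0\le\beta<1$, and put $\rho=-\frac1{2\pi}\log(1-\beta^2)$.*

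*(i) There is a unique Schwartz function $w$ such that $b=-\beta$ and $a$ has no zeros in $\overline{\mathbb C_+}$. It satisfies $1/a\in\mathcal H^\infty$ and $\|w\|_2^2=\int\rho$.*

*(ii) There is $\alpha\in C_c^\infty(\mathbb R)$ with $2|\alpha|^2=\rho$ such that, for every $R$, uniformly for $|x|\le Rt$ as $t\to\infty$,*
$$S_{-t}w(x)=t^{-1/2}\alpha(k)\,e^{-ix^2/4t-i\rho(k)\log t}+O(t^{-3/4}),\qquad k=-\frac x{2t}. \tag{2.11}$$

Part (i) is the inverse scattering theorem [FT, Part I, Chapter II]. Part (ii) is the main theorem of [BJM] in the absence of solitons, applied to $\bar w$, since $S_{-t}w=\overline{S_t\bar w}$. The smoothness of $\alpha$ follows from the explicit formula there, because $\sqrt\rho$ is smooth and $\arg b$ is constant.

### 2.4. Gaussian estimates

Since $\mathbb E\|u_0\|_{H^1}^2\lesssim\epsilon^2L$, we can fix $C_0$ so that the ball
$$\mathcal B_\epsilon=\{e\in H^1(\mathbb T_L):\|e\|_{H^1}\le C_0\epsilon\sqrt L\}$$
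contains $u_0$ with probability at least $\frac12$. Let
$$\mathcal K_\epsilon(r)=\{p+e:\ \mathcal C(p)\le r,\ e\in\mathcal B_\epsilon\}.$$
The squared Cameron–Martin norm of the law of $u_0$ is $2\epsilon^{-2}\mathcal C$. Borell's isoperimetric inequality and the Cameron–Martin formula for symmetric sets [Bog] give, respectively,
$$\mathbb P\big(u_0\notin\mathcal K_\epsilon(r)\big)\le e^{-r/\epsilon^2},\qquad\mathbb P(u_0\in p+\mathcal B_\epsilon)\ge\tfrac12e^{-\mathcal C(p)/\epsilon^2}. \tag{2.12}$$

## 3. An overview of the proof

By (2.12), it remains to prove two deterministic statements. The first says that a late wave of height $z$ costs at least $I(z)$. The second says that this cost can be achieved in a way that survives the noise.

**Lemma 3.1.** *Let $\epsilon_j\to0$ and $1\ll t_j\ll L_j\ll\epsilon_j^{-2}$. Let $v_j\in\mathcal K_{\epsilon_j}(r_j)$ with $r_j\to r$, and suppose that $S_{t_j}v_j(0)\to z>0$. Then $r\ge I(z)$.*

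*Suppose that $r=I(z)$, and that $k_*$ is unique if $z\ge z_c$. Then $\|v_j\|_\infty\to0$, and $S_{t_j}v_j$ converges in $L^2\cap L^\infty([-L_j/2,L_j/2])$ to a function in $H^1(\mathbb R)$ whose Weyl functions both equal (1.5).*

**Lemma 3.2.** *Assume (1.4). Let $\beta\in C_c^\infty(\{n>0\})$ with $0\le\beta<1$, and let $\rho$ be as in Lemma 2.4. There are $p_\epsilon\in H^1(\mathbb T_L)$ such that*
$$\mathcal C(p_\epsilon)\to\int\frac\rho n\,dk,\qquad\sup_{e\in\mathcal B_\epsilon}\Big|S_T(p_\epsilon+e)(0)-\frac1{2\pi}\int\operatorname{artanh}\beta\,dk\Big|\to0 .$$

*Proof of Theorems 1.1 and 1.2 assuming Lemmas 3.1 and 3.2.*

**Upper bound.** Fix $r<I(z)$. The set $\mathcal K_\epsilon(r)$ is bounded in $H^1$, uniformly for small $\epsilon$. It is invariant under translations and phase rotations. By Lemma 3.1 and the monotonicity of $I$, for small $\epsilon$ no solution starting in $\mathcal K_\epsilon(r)$ reaches height $z$ during $[T,T']$. By (2.12), both probabilities in Theorem 1.1 are then at most $e^{-r/\epsilon^2}$.

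**Lower bound.** Write $\beta=\tanh s$, so that $\rho=\frac1\pi\log\cosh s$. Associate with $s\ge0$
$$\text{the height }\ \frac1{2\pi}\int s\,dk\qquad\text{and the cost }\ \frac1\pi\int\frac{\log\cosh s}{n}\,dk .$$
We have $F(y)=y\operatorname{artanh}y-\log\cosh\operatorname{artanh}y$. So $s=\operatorname{artanh}(\mu_zn)$ has height $\min(z,z_c)$ and cost $I(\min(z,z_c))$.

If $z>z_c$, add to $s$ a narrow bump of integral $2\pi(z-z_c)$ at a maximum of $n$. Since $\log\cosh$ is $1$-Lipschitz, the cost increases by at most $2(z-z_c)/n_*+o(1)$ as the bump narrows.

Now apply this construction to a height slightly above $z$, truncate to a compact subset of $\{n>0\}$, and mollify. For any $r>I(z)$ we obtain a nonnegative $s\in C_c^\infty(\{n>0\})$ with height greater than $z$ and cost less than $r$. Lemma 3.2 and (2.12) give $\mathbb P(|u(T,0)|\ge z)\ge\frac12e^{-r/\epsilon^2}$ for small $\epsilon$. This proves Theorem 1.1.

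**Shape.** By Theorem 1.1 and (2.12), there are $r_\epsilon\downarrow I(z)$ such that
$$\mathbb P\big(u_0\in\mathcal K_\epsilon(r_\epsilon)\ \big|\ |u(T,0)|\ge z\big)\to1 .$$
Take any sequence $v_j\in\mathcal K_{\epsilon_j}(r_{\epsilon_j})$ with $|S_Tv_j(0)|\ge z$, and rotate it so that $S_Tv_j(0)>0$. The first part of Lemma 3.1 forces $S_Tv_j(0)\to z$, so the second part applies. Such sequences exist, and hence so does $W_z$. It is unique by Lemma 2.3. Theorem 1.2 follows. ∎

Lemma 3.1 rests on Lemma 2.2 and on the following comparison between nonlinear and linear spectra.

**Lemma 3.3.** *Let $1\ll t_j\ll L_j$, and let $v_j$ be bounded in $H^1(\mathbb T_{L_j})$. Suppose that $\nu_{v_j}\to\nu$ weakly and that $S_{t_j}v_j\to w$ locally uniformly on $\mathbb R$.*

*(i) If $v_j(\cdot+y_j)\to\varphi$ locally uniformly for some points $y_j$, then $\rho_w+\frac1{2\pi}|\hat\varphi|^2\le\nu_{ac}$ almost everywhere.*

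*(ii) If $\|v_j\|_\infty\to0$, then $-\log|a_w(k+i\kappa)|\le\pi P_\kappa*\nu(k)$ on $\mathbb C_+$.*

The reason for (i) is that radiation of frequency $k$ travels at speed $2k$. The data can be large only near a few points, and each such point sends a single frequency to $(t_j,0)$. All other frequencies come from regions where the scattering problem is nearly linear.

We prove Lemma 3.3 in Section 4, Lemma 3.1 in Section 5, and Lemma 3.2 in Section 6.

## 4. Transport of radiation

### 4.1. A transport inequality

Let $v$ be smooth on $\mathbb T_L$, with $M=\|v\|_2^2$, and let $u=S_tv$. Let $\mathcal M(\zeta)$ be the propagator of (2.1) across $[0,L]$ at time $0$. For $\kappa>0$ it is a contraction with determinant $e^{i\zeta L}$. Write its spectral radius as $e^{-\gamma(\zeta)}$. Then $\gamma$ is nonnegative and superharmonic.

As $\zeta=i\kappa\to i\infty$, (2.4) gives $\mathcal M_{11}=1-M/\kappa+o(1/\kappa)$. Integrating (2.1) from the initial vector $(0,1)$ gives $A=O(1/\kappa)$, and then $\mathcal M_{22}=O(\kappa^{-2})$. Hence $\kappa\gamma(i\kappa)\to M$. By Lemma 2.1,
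$$\int\gamma(k+i\kappa)\,dk\le\pi M. \tag{4.1}$$

Fix $\kappa>0$. Choose, measurably in $k$, an eigenvector of $\mathcal M$ for an eigenvalue of largest modulus. Let $m(t,x)$ solve (2.1) and (2.2) with this value at $(0,0)$. By periodicity of $u$, $m(t,x+L)$ is a constant multiple of $m(t,x)$.

Put $h=-\log|m|^2$ and $f=B/A$. By (2.3),
$$h_x=\frac{2\kappa|f|^2}{1+|f|^2}\ge0,\qquad\int_{\mathbb T_L}h_x\,dx=2\gamma,\qquad|h_t+2kh_x|\le\sqrt{8\kappa}\,|u|\sqrt{h_x}. \tag{4.2}$$

Fix a $1$-Lipschitz function $\Phi$ with $1_{[-1,1]}\le\Phi\le1_{[-2,2]}$. For $t,\delta>0$ and $0\le\tau\le t$, define
$$H(\tau,k)=\int_{\mathbb R}\Phi\Big(\frac{x+2k(t-\tau)}{2\delta t}\Big)h_x(\tau,x)\,dx .$$

**Lemma 4.1.** *If $K=[-R,R]$ and $(2R+4\delta)t\le L/2$, then*
$$\int_K|H(t,k)-H(0,k)|\,dk\le8\sqrt\pi\,M\sqrt{\kappa/\delta}.$$

*Proof.* Integration by parts gives $\partial_\tau H=-\int(\partial_x\Phi)(h_t+2kh_x)\,dx$. The integrand is supported where $|x+2k(t-\tau)|\le4\delta t$, which implies $|x|\le L/2$. For fixed $x$, this condition confines $k$ to an interval of length $4\delta t/(t-\tau)$.

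By (4.2), (4.1) and the Cauchy–Schwarz inequality in $(x,k)$,
$$\int_K|\partial_\tau H|\,dk\le\frac{\sqrt{8\kappa}}{2\delta t}\Big(\frac{4\delta t}{t-\tau}M\Big)^{1/2}(2\pi M)^{1/2}.$$
Integrate in $\tau$. ∎

### 4.2. Linearization where the local mass is small

At time $0$ we compare $f$ with the periodic function
$$f^0(x)=-\int_{-\infty}^xe^{i\zeta(x-y)}v(y)\,dy.$$
By Parseval's identity,
$$2\kappa\|f^0\|^2_{L^2(\mathbb T_L)}=2\pi P_\kappa*\nu_v(k). \tag{4.3}$$

**Lemma 4.2.** *Let $J=[x_0,x_1]$ and $0<c\le1/100$. Suppose that $\int_{J'}|v|^2\le c\kappa$ for every interval $J'\subset J$ of length at most $1/\kappa$. Suppose also that $|f(x_0)|,|f^0(x_0)|\le\eta\le\sqrt c$. Then*
$$h(0,x_1)-h(0,x_0)\le(1-8c)^{-2}\big(\sqrt{2\kappa}\,\|f^0\|_{L^2(J)}+2\eta\big)^2 .$$

*Proof.* The function $f$ solves $f_x=i\zeta f-v-\bar vf^2$. Put $E\psi(x)=\int_{x_0}^xe^{-\kappa(x-y)}\psi(y)\,dy$. The hypothesis gives $E|v|\le2\sqrt c$ and $E|v|^2\le2c\kappa$ on $J$.

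Since $|f|\le\eta+E(|v|(1+|f|^2))$, a continuity argument gives $|f|\le5\sqrt c$ on $J$. Therefore
$$|f-f^0|\le2\eta e^{-\kappa(x-x_0)}+E(|v||f|^2)\le2\eta e^{-\kappa(x-x_0)}+5\sqrt c\,(2c\kappa)^{1/2}(E|f|^2)^{1/2}.$$
Taking $L^2(J)$ norms gives $\|f-f^0\|\le2\eta/\sqrt{2\kappa}+8c\|f\|$. Finally, $h_x\le2\kappa|f|^2$. ∎

### 4.3. Proof of Lemma 3.3

Each $S_{t_j}$ is continuous on $H^1$, so we may assume that $v_j$ is smooth. We attach the index $j$ to the objects above, with $t=t_j$. Implicit constants may depend on $\sup_j\|v_j\|_{H^1}$.

**Step 1: the final time.** We claim that for every $\zeta\in\mathbb C_+$, and along every subsequence,
$$-2\log|a_w(\zeta)|\le\lim_{R\to\infty}\liminf_j\big[h_j(t_j,R)-h_j(t_j,-R)\big]. \tag{4.4}$$
Normalize $m_j(t_j,\cdot)$ to have length one at $x=0$. After extraction it converges locally uniformly to a nonzero solution $m^*$ of (2.1) with potential $w$. The bracket then tends to $\log(|m^*(-R)|^2/|m^*(R)|^2)$, which increases with $R$.

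If $m^*$ is unbounded at $-\infty$, this quantity tends to $+\infty$. Otherwise $m^*$ is a multiple of the left Jost solution, and it tends to $-2\log|a_w|$. By compactness of the unit sphere and monotonicity in $R$, the convergence gives (4.4) regardless of the extraction.

**Step 2: exceptional frequencies.** We may take $|y_j|\le L_j/2$. Let $\lambda_j$ be the image of $|v_j|^2dx$ on $[-L_j/2,L_j/2]$ under $x\mapsto-x/2t_j$. After extraction, $\lambda_j$ converges vaguely to a finite measure $\lambda$, and $-y_j/2t_j\to k_0\in[-\infty,\infty]$.

Fix $c\le1/100$ and a bounded interval $K$. For $\kappa>0$, put $\delta=\kappa/c$. Let $N_\kappa$ be the set of $k$ within distance $4\delta$ of $k_0$, or of an atom of $\lambda$ of mass at least $c\kappa$. Since $\lambda$ is finite, the number of such atoms is $o(1/\kappa)$. Hence $|N_\kappa|\to0$ as $\kappa\to0$.

Define
$$\mathcal R_\kappa(k)=\liminf_j\big(|H_j(t_j,k)-H_j(0,k)|+c\,\gamma_j(k+i\kappa)\big).$$
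Lemma 4.1, (4.1) and Fatou's lemma give $\int_K\mathcal R_\kappa\,dk\lesssim\sqrt c$, uniformly in $\kappa$.

**Step 3: the initial time.** Fix $k\in K\setminus N_\kappa$ with $\mathcal R_\kappa(k)<\infty$. Pass to a subsequence that realizes the lower limit. Along it $\gamma_j$ is bounded.

Let $J_j=-2t_j[k-3\delta,k+3\delta]$. For large $j$, every subinterval of $J_j$ of length $1/\kappa$ carries mass at most $c\kappa$. Otherwise $\lambda$ would have an atom of mass at least $c\kappa$ in $[k-3\delta,k+3\delta]$.

The weight in $H_j(0,k)$ is supported in $-2t_j[k-2\delta,k+2\delta]$. The part of $J_j$ to the left of this interval has length $2\delta t_j\to\infty$. The integrals of $\partial_xh_j$ and $|f_j^0|^2$ over it are bounded. So it contains a point at which both $f_j$ and $f^0_j$ are $o(1)$. Lemma 4.2, applied from that point, gives
$$\limsup_jH_j(0,k)\le(1-8c)^{-2}\limsup_j2\kappa\|f_j^0\|_{L^2(J_j)}^2 .$$

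The functions $f_j^0(\cdot+y_j)$ converge locally uniformly to the analogous function built from $\varphi$. The distance on the torus between $y_j$ and $J_j$ tends to infinity. So we may subtract the contribution of $\varphi$ from (4.3):
$$\limsup_j2\kappa\|f_j^0\|_{L^2(J_j)}^2\le2\pi P_\kappa*\Big(\nu-\frac{|\hat\varphi|^2}{2\pi}\Big)(k).$$
For fixed $R$ and large $j$, the bracket in (4.4) is at most $H_j(t_j,k)$. We conclude that for $k\in K\setminus N_\kappa$,
$$-2\log|a_w(k+i\kappa)|\le\frac{2\pi}{(1-8c)^2}\,P_\kappa*\Big(\nu-\frac{|\hat\varphi|^2}{2\pi}\Big)(k)+\mathcal R_\kappa(k).$$

**Step 4: proof of (i).** Let $\kappa\to0$ along a sequence with $\sum|N_\kappa|<\infty$. Almost every $k$ lies in only finitely many of the sets $N_\kappa$. Taking boundary values and using Fatou's lemma, we obtain
$$\int_K\Big(\rho_w-(1-8c)^{-2}\Big(\nu_{ac}-\frac{|\hat\varphi|^2}{2\pi}\Big)\Big)_+dk\lesssim\sqrt c .$$
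Letting $c\to0$ proves (i).

**Step 5: proof of (ii).** Fix $\kappa$. By (4.1) and Fatou's lemma, for almost every $k$ the sequence $\gamma_j(k+i\kappa)$ has a bounded subsequence. Along it there is again a point at which $f_j$ and $f_j^0$ are $o(1)$.

Since $\|v_j\|_\infty\to0$, Lemma 4.2 applies on a full period starting from that point, with $c$ arbitrarily small. With (4.3) it gives $\limsup\gamma_j\le\pi P_\kappa*\nu(k)$. The bracket in (4.4) is at most $2\gamma_j$. This proves (ii) for almost every $k$, and by continuity for all $k$. ∎

## 5. The cost and the shape of a rogue wave

### 5.1. Proof of Lemma 3.1

Write $v_j=p_j+e_j$ with $\mathcal C(p_j)\le r_j$ and $\|e_j\|_{H^1}\to0$. Since $\langle k\rangle^2n$ is bounded, $v_j$ is bounded in $H^1$.

After extraction, $\nu_{v_j}$ and $\nu_{p_j}$ converge weakly to the same measure $\nu$. Also $S_{t_j}v_j\to w\in H^1(\mathbb R)$ locally uniformly, with $w(0)=z$. Write $\beta=\beta_w$ and $\rho=\rho_w$. Lower semicontinuity of $1/n$, conservation of mass, and Lemma 3.3(i) give, respectively,
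$$\int\frac{d\nu}n\le r,\qquad\|w\|_2^2\le\nu(\mathbb R),\qquad\rho\,dk\le d\nu .$$
In particular $\beta=0$ almost everywhere on $\{n=0\}$.

Take $\mu=\mu_z$, so that $1/n-\mu\ge0$. By Lemma 2.2,
$$\begin{aligned}
2\mu z&\le\mu\|w\|_2^2+\frac\mu\pi\int\log(1+\beta)\\
&\le\mu\,\nu(\mathbb R)+\frac\mu\pi\int\log(1+\beta)\\
&\le r-\int_{\{n>0\}}\Big(\frac1n-\mu\Big)\rho+\frac\mu\pi\int\log(1+\beta)\\
&=r+\frac1{2\pi}\int_{\{n>0\}}\frac{(1+\mu n)\log(1+\beta)+(1-\mu n)\log(1-\beta)}{n}\,dk\\
&\le r+\Lambda(\mu).
\end{aligned} \tag{5.1}$$
In the last step we used that $(1+y)\log(1+\beta)+(1-y)\log(1-\beta)\le2F(y)$ for $0\le y\le1$, with equality only if $\beta=y$. This proves $r\ge I(z)$.

Suppose now that $r=I(z)$. Then every inequality in (5.1) is an equality. Moreover $\mu n<1$ except possibly at $k_*$. Hence
$$\|w\|_2^2=\nu(\mathbb R),\qquad\beta=\mu n\ \text{ a.e.},\qquad d\nu=\rho\,dk+c_*\delta_{k_*},$$
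where $c_*=0$ if $z<z_c$. We have $\rho+\frac1\pi\log(1+\beta)=\frac1\pi\operatorname{artanh}\beta$. So equality in the first line of (5.1) gives $c_*=2(z-z_c)_+$, that is,
$$d\nu+\frac1\pi\log(1+\beta)\,dk=2\,d\xi_z. \tag{5.2}$$
The equality of masses upgrades the convergence to $L^2([-L_j/2,L_j/2])$. Interpolation with the $H^1$ bound gives convergence in $L^\infty$.

Since $\nu_{ac}=\rho$, Lemma 3.3(i) shows that every local limit $\varphi$ of translates of $v_j$ vanishes. Therefore $\|v_j\|_\infty\to0$.

By Lemma 3.3(ii), $a_w$ has no zeros, and $\pi P_\kappa*\nu+\log|a_w|$ is a nonnegative harmonic function. Multiplied by $\kappa$, its value at $i\kappa$ tends to $\nu(\mathbb R)-\|w\|_2^2=0$. It vanishes by Lemma 2.1, so
$$a_w(\zeta)=\exp\Big(-i\int\frac{d\nu(p)}{\zeta-p}\Big).$$

By the equality case of Lemma 2.2, the two Weyl functions coincide, $a_w=A^2-B^2$, and $(A-B)^2=O_\beta$. Using (5.2),
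$$\frac{A-B}{A+B}=\frac{O_\beta}{a_w}=\exp\Big(2i\int\frac{d\xi_z(p)}{\zeta-p}\Big).$$
This says that $B/A$ equals (1.5). By Lemma 2.3 the limit $w$ does not depend on the subsequence, so the whole sequence converges. ∎

### 5.2. Proof of Corollary 1.3

Let $Q$ be the rogue wave of infinite order at time $0$, normalized to have height one. We use the following facts from [BLaM, (1.3), Theorem 1.9 and (1.47)], translated to our conventions: $Q\in L^2$, $\|Q\|_2^2=2$, and both Weyl functions of $Q$ equal $-\tanh(i/\zeta)$.

Put $V_z(x)=z^{-1}e^{-ik_*x/z}W_z(x/z)$. By Section 5.1, $\|W_z\|_2^2=2z+O(1)$, so $\|V_z\|_2^2\to2$. The Weyl functions of $V_z$ are obtained by evaluating (1.5) at $k_*+z\zeta$. They converge to $-\tanh(i/\zeta)$.

Let $V$ be a weak limit point of $V_z$ in $L^2$, and fix $\zeta=i\kappa$ with $\kappa\ge8$. For large $z$, the left Jost solutions of $V_z$ satisfy $|m|\le1$ and $|A|\ge\frac12$. By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to a bounded nonzero solution for the potential $V$. This is a multiple of the left Jost solution of $V$. The same argument applies on the right.

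So $V$ and $Q$ have the same Weyl functions, and $V=Q$ by Lemma 2.3. Since the norms converge, the convergence is strong. ∎

## 6. Error control and the lower bound

### 6.1. Stability of the scattering data

Let $\mathcal D_\ell$ be the set of the $2^\ell$ dyadic subintervals of generation $\ell$ of a bounded interval $J$. The left and right halves of an interval $\Omega$ are $\Omega^-$ and $\Omega^+$.

Let $U(x)$ be a unitary solution of a linear system with integrable skew-Hermitian coefficients, and let $U_\Omega$ be its propagator across $\Omega$. For an integrable matrix function $E$, put $E_\Omega=\int_\Omega E$. Then
$$\Big\|\int_JEU\Big\|,\ \ \Big\|\int_JU^{-1}EU\Big\|\ \le\ \|E_J\|+2\sum_{\ell\ge0}\sum_{\Omega\in\mathcal D_\ell}\|U_{\Omega^-}-1\|\,\|E_{\Omega^+}\|. \tag{6.1}$$
To see this, replace $U$ on each $\Omega\in\mathcal D_\ell$ by its value at the left endpoint. These step functions converge uniformly to $U$. Passing from generation $\ell$ to $\ell+1$ changes the value only on the intervals $\Omega^+$, where it is multiplied by $U_{\Omega^-}$. Summing these changes gives (6.1).

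**Lemma 6.1.** *Let $v,e\in L^1\cap L^2(\mathbb R)$. Then $\|U[v+e]-U[v]\|\le\|e\|_{L^1}$ for every $k$. If $e$ is supported in an interval $J$ with $|J|\ge2$, then for every bounded interval $K$,*
$$\int_K\|U[v+e]-U[v]\|\,dk\lesssim_K(1+\|v\|_2+\|e\|_2)\,\|e\|_2\log|J| .$$

*Proof.* For $0\le s\le1$, let $U(x)=U_{(-\infty,x)}[v+se]$ and $E=X[e]$. Duhamel's formula gives
$$\|\partial_sU[v+se]\|=\Big\|\int U^{-1}EU\,dx\Big\|.$$
This proves the first claim.

For the second, apply (6.1), noting that $\|E_\Omega\|=|\widehat{e1_\Omega}(k)|$. The first term contributes $O_K(\|e\|_2)$. By (2.7), Plancherel's theorem and the Cauchy–Schwarz inequality, each generation contributes $O(\|v+se\|_2\|e\|_2)$ to the integral over $K$.

We may also bound each of the two factors by an $L^1$ norm. This shows that generation $\ell$ contributes at most $|K|\,2^{-\ell}|J|\,\|v+se\|_2\|e\|_2$. Use the smaller bound, sum in $\ell$, and integrate in $s$. ∎

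On the torus, the evolution of the scattering data also involves (2.2) at the boundary of the period.

**Lemma 6.2.** *Consider a sequence of smooth solutions $u$, times $T\ge2$ and points $x_0$. Let $G(k)$ be the propagator of (2.2) at $x=x_0$ from time $0$ to $T$, and put*
$$\eta^2=\int_0^T\big(|u|^2+|u_x|^2\big)(t,x_0)\,dt.$$
*If $\eta\log T\to0$, then $G-D_T\to0$ locally in measure in $k\in\mathbb R$.*

*Proof.* The matrix $D_T^{-1}G$ is the propagator for the coefficient matrix
$$\begin{pmatrix}-i|u|^2&-\bar\phi\\ \phi&i|u|^2\end{pmatrix},\qquad\phi=(ku-iu_x)e^{ik^2t}.$$
Removing the diagonal changes this propagator by at most $\eta^2$. Let $E$ be the off-diagonal part and $U_\Omega$ its propagators. With $J=[0,T]$, put
$$\Sigma_\ell=\Big(\sum_{\Omega\in\mathcal D_\ell}\|U_\Omega-1\|^2\Big)^{1/2},\qquad Z_\ell=\Big(\sum_{\Omega\in\mathcal D_\ell}\|E_\Omega\|^2\Big)^{1/2},\qquad Z=\sum_{\ell\ge0}Z_\ell .$$

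We have $U_\Omega-1=\int_\Omega EU$, with $U$ normalized at the left endpoint of $\Omega$. Applying (6.1) on each $\Omega\in\mathcal D_\ell$ gives
$$\Sigma_\ell\le Z_\ell+2\sum_{\ell'>\ell}\Sigma_{\ell'}Z_{\ell'}.$$
Also $\sup_\ell\Sigma_\ell\le\|E\|_{L^1}<\infty$. Hence $\Sigma_0\le2Z$ at every $k$ where $Z\le\frac14$.

Let $K\subset\mathbb R\setminus\{0\}$ be compact. Plancherel's theorem in the variable $k^2$ gives $\|Z_\ell\|_{L^2(K)}\lesssim_K\eta$. The Cauchy–Schwarz inequality gives $\|Z_\ell\|_{L^2(K)}\lesssim_K(2^{-\ell}T)^{1/2}\eta$. Therefore $\|Z\|_{L^2(K)}\lesssim_K\eta\log T\to0$. ∎

The last lemma returns from scattering data to the value at the origin. Its uniqueness step is the usual vanishing argument for the focusing Riemann–Hilbert problem [Zh].

**Lemma 6.3.** *Let $w$ be as in Lemma 2.4. Let $w_j\in L^1(\mathbb R)$ be bounded in $L^2\cap L^\infty$ and uniformly $\frac12$-Hölder on $[-1,1]$. If $U[w_j]\to U[w]$ locally in measure, then $w_j(0)\to w(0)$.*

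*Proof.* By (2.7) on the two half-lines, $A_j-1$, $B_j$, $\tilde A_j-1$ and $\tilde B_j$ are bounded in $\mathcal H^2$. Extract weak limits. Since $(a_j,b_j)\to(a,b)$ boundedly and locally in measure, the relations (2.6) pass to the limit.

Let $A',B',\tilde A',\tilde B'\in\mathcal H^2$ be the differences between the limits of $A_j,B_j,\tilde A_j,\tilde B_j$ and the corresponding functions for $w$. They also satisfy (2.6). Hence, on $\mathbb R$,
$$|\tilde A'|^2+|\tilde B'|^2=\frac{A'\tilde A'-B'\tilde B'}{a}.$$
The right side belongs to $\mathcal H^1$, so its integral is zero. Thus $\tilde A'=\tilde B'=0$, and (2.6) gives $B'=0$.

It follows that $B_j(i\kappa)\to B(i\kappa)$ for each $\kappa>0$. The uniform expansion (2.5) now gives $w_j(0)\to w(0)$. ∎

### 6.2. Proof of Lemma 3.2

**Step 1: the target wave.** Let $w$ be given by Lemma 2.4. The potential $\overline{w(-x)}$ has scattering data $(a,\bar b)=(a,b)$, so it equals $w$. Thus $w(0)$ is real, $\tilde A=A$ and $\tilde B=B$.

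On $\mathbb R$ we get $|A-B|^2=1-b=1+\beta$. The bounded factor $A-B$ of $a=(A-B)(A+B)$ is bounded away from zero in $\mathbb C_+$, so it is outer. Hence $(A-B)^2=O_\beta$, and (2.9) gives
$$w(0)=\frac12\int\rho\,dk+\frac1{2\pi}\int\log(1+\beta)\,dk=\frac1{2\pi}\int\operatorname{artanh}\beta\,dk .$$

**Step 2: the initial data.** Let $y=S_{-T}w$, and let $q$ be the main term of (2.11) at $t=T$. Choose $R$ so large that $q$ is supported in $|x|\le RT$.

On this interval the $L^2$ norm of $y-q$ is $O(T^{-1/4})$. Since $\|q\|_2^2=\int\rho=\|y\|_2^2$, the mass of $y$ outside the interval is also $O(T^{-1/4})$. Hence $\|y-q\|_2\lesssim T^{-1/8}$.

Define $p$ on $\mathbb R$ by
$$\hat p(k)=\sqrt{4\pi}\,e^{-i\pi/4}\,\alpha(k)\,e^{-i\rho(k)\log T}e^{ik^2T}.$$
Then $|\hat p|^2=2\pi\rho$. The free Schrödinger flow satisfies
$$\big\|e^{i\tau\partial_x^2}\psi-(4\pi i\tau)^{-1/2}e^{ix^2/4\tau}\hat\psi(x/2\tau)\big\|_2\le\frac{\|x^2\psi\|_2}{4|\tau|}.$$
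With $\tau=-T$ this gives $\|p-q\|_2\lesssim T^{-1}\log^2T$. Moreover $\|xp\|_2\lesssim T$, and $\|xy\|_2\lesssim T$ because $\frac d{dt}\|xu\|_2\le2\|u_x\|_2$. Therefore
$$\|p-y\|_2\lesssim T^{-1/8},\qquad\|p-y\|_{L^1(|x|\ge T^3)}\lesssim T^{-1/2}. \tag{6.2}$$
Since $T\ll L$, two integrations by parts give $|p(x)|\lesssim x^{-2}\log^2T$ for $|x|\ge L/4$. So
$$\|p\|_{L^1(|x|\ge L/4)}\lesssim L^{-1}\log^2T\to0. \tag{6.3}$$

Let $p_\epsilon=\sum_{\ell\in\mathbb Z}p(\cdot+\ell L)$. Its Fourier coefficients are $L^{-1/2}\hat p(k)$. Hence $p_\epsilon$ is bounded in $H^1(\mathbb T_L)$, and
$$\mathcal C(p_\epsilon)=\frac{2\pi}L\sum_{k\in\operatorname{supp}\rho}\frac{\rho(k)}{n(k)}\to\int\frac\rho n\,dk .$$

**Step 3: adding the noise.** Take any sequence $\epsilon\to0$ and any $e\in\mathcal B_\epsilon$. By continuity of the flow we may assume that $e$ is smooth. Let $u(t)=S_t(p_\epsilon+e)$, which is bounded in $H^1$. By averaging, there is $x_0\in[L/4,3L/4]$ with
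$$\int_0^T\big(|u|^2+|u_x|^2\big)(t,x_0)\,dt\lesssim T/L. \tag{6.4}$$
Let $J=[x_0-L,x_0]$. This interval contains $[-L/4,L/4]$.

We pass from $y$ to $u(0)1_J$ in four steps, applying Lemma 6.1 to each.

1. Add $(p-y)1_{\{|x|\le T^3\}}$. By (6.2), $U$ changes by $O(T^{-1/8}\log T)$ in $L^1_{loc}$.
2. Add the rest of $p-y$. By (6.2), $U$ changes by $O(T^{-1/2})$.
3. Replace $p$ by $p_\epsilon1_J$. Their $L^1$ distance is at most twice the quantity in (6.3).
4. Add $e1_J$. Then $U$ changes by $O(\epsilon\sqrt L\log L)$ in $L^1_{loc}$.

By (1.4), $U[u(0)1_J]-U[y]\to0$ locally in measure.

**Step 4: the evolution.** Let $\mathcal M(t)$ be the propagator of (2.1) across $J$ at time $t$, for real $\zeta=k$. Compatibility and periodicity give $\mathcal M(T)=G\mathcal M(0)G^{-1}$, with $G$ as in Lemma 6.2. Also
$$U[u(t)1_J]=\operatorname{diag}(1,e^{-ikx_0})\,\mathcal M(t)\,\operatorname{diag}(1,e^{ik(x_0-L)}).$$
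By (6.4) and (1.4), Lemma 6.2 applies. Since diagonal matrices commute, we obtain
$$U[u(T)1_J]-D_T\,U[u(0)1_J]\,D_T^{-1}\to0$$
locally in measure.

Finally, $D_TU[y]D_T^{-1}=U[w]$, so Step 3 gives $U[u(T)1_J]\to U[w]$ locally in measure. Lemma 6.3 yields $u(T,0)\to w(0)$. The sequence was arbitrary, so the convergence is uniform in $e\in\mathcal B_\epsilon$. ∎
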